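# Compressible Gravity-Capillary Water Waves with Vorticity: The Sharp Preparation Threshold for the Incompressible Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 3D compressible isentropic Euler equations for a liquid of finite depth with a free surface, under gravity and surface tension, with vorticity. Let $\lambda$ be the Mach number and $\sigma\in(0,1]$ the surface tension coefficient. For smooth data we prove Sobolev estimates that are uniform in $\lambda$ and $\sigma$, and the incompressible limit, when the initial acoustic waves have amplitude
$$O\big((\lambda^2+\sigma^{1/3}\lambda^{2/3})\,|\log\lambda|\big).$$
For fixed $\sigma$ this goes beyond well-prepared data. For horizontally periodic flows we prove that this amplitude is optimal, including the logarithm. Above it, sound waves excite short surface waves by parametric resonance, and uniform estimates fail with any finite loss of derivatives. In particular, they fail for ill-prepared data.

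## 1. Introduction

Let $\Sigma=\mathbb R^2$ or $\Sigma=\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. The liquid occupies $\Omega_t=\{x'\in\Sigma,\ -b<x_3<\psi(t,x')\}$, where $b>10$. Its free surface is $\Gamma_t$ and its bottom is $\Gamma_b$. The velocity $u$, density $\rho$, pressure $p$ and enthalpy $h=\int_1^\rho p'(r)r^{-1}dr$ satisfy
$$
\begin{cases}
D_tu+\nabla h=-ge_3,\qquad D_t\log\rho+\operatorname{div}u=0&\text{in }\Omega_t,\\
\partial_t\psi=u\cdot N,\qquad p=\sigma\mathcal H&\text{on }\Gamma_t,\\
u_3=0&\text{on }\Gamma_b.
\end{cases}\tag{1.1}
$$
Here $g>0$, $D_t=\partial_t+u\cdot\nabla$, $N=(-\nabla\psi,1)$ and $\mathcal H=-\operatorname{div}(\nabla\psi/|N|)$.

### 1.1. The equation of state and the fixed domain

We take $p=\lambda^{-2}\mathsf p(\rho)$, where $\mathsf p$ is smooth near $1$, $\mathsf p(1)=0$ and $\mathsf p'(1)=1$. This includes the Tait laws. Then $\log\rho=\mathfrak e(\lambda^2h)$ with $\mathfrak e(0)=0$ and $\mathfrak e'(0)=1$.

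We write $\check h=h+gx_3$. On $\mathbb R^2$, the condition $\check h\in H^r$ says that the liquid is hydrostatic at infinity. We write $\beta=h|_{\Gamma_t}$. It is a smooth function of $\sigma\mathcal H$, with derivative $1/\rho$.

Let $\Omega=\Sigma\times(-b,0)$ and $\Phi(t,x)=(x',x_3+\chi(x_3)\psi(t,x'))$. The fixed cutoff $\chi$ equals $1$ on $[-1,0]$, vanishes near $-b$, and satisfies $|\chi'|\le1/4$. We set $\|f\|_r=\|f\circ\Phi\|_{H^r(\Omega)}$ and $|f|_r=\|f\|_{H^r(\Sigma)}$.

The compatibility conditions of order $j$ are $D_t^j(h-\beta)=0$ on $\Gamma_0$ and $D_t^ju_3=0$ on $\Gamma_b$, with time derivatives computed from the equations. We use the local theory of Luo and Zhang [LZ, §1.6], read with the hydrostatic normalization above. It is written for $\mathbb R^2$, and its proof is the same on $\mathbb T^2$.

**Local theory.** *Fix $\lambda,\sigma>0$ and an integer $n\ge4$. Let*
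$$\mathsf E_n=\sum_{j\le n}\Big(\|\partial_t^j((u,\check h)\circ\Phi)\|_{H^{n-j}(\Omega)}+|\partial_t^j\psi|_{n+1-j}\Big).$$
*Data with $|\psi_0|_{L^\infty}\le1$ and $\mathsf E_n(0)<\infty$ that are compatible up to order $n-1$ generate a unique solution with $\mathsf E_n$ bounded. The time of existence depends only on $\mathsf E_n(0)$, $n$, $\lambda$ and $\sigma$.*

### 1.2. An overview of previous results

A smooth acoustic wave of amplitude $\delta$ has $\operatorname{div}u\sim\delta$ and $\partial_t^ju\sim\delta\lambda^{-j}$. Data are called *well-prepared* if $\delta=O(\lambda)$ and *ill-prepared* if $\delta\sim1$. In the whole space and in fixed domains, uniform estimates hold in both cases [KM, MS, A].

With a free surface, the first results [LL, Lu, DL] assume that high-order time derivatives are bounded initially; see also [WZZ]. For $\sigma=0$, Zhang [Z1] reduced the assumption to $\delta=O(\lambda^2)$. Luo and Zhang [LZ] proved estimates that are uniform in both $\lambda$ and $\sigma$. They assume, among other bounds, that $\partial_t^2u(0)=O(1)$, so that again $\delta=O(\lambda^2)$. They regard this as the minimal requirement, and they raise the question of ill-prepared data.

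For two-phase current-vortex sheets, Zhang [Z2] removed the bound on time derivatives of order two and higher, keeping the bound on the first one. Dissipation also helps. Masmoudi, Rousset and Sun [MRS] reach $\delta=O(\lambda^{1/2})$ for the Navier–Stokes equations, and Gu and Wang [GW] treat heat-conducting fluids. For recent low-regularity theory at fixed Mach number, see [TZ].

### 1.3. The goal of this paper

We determine how large $\delta$ can be. The answer is expressed through
$$\delta_*=\lambda^2+(\sigma\lambda^2)^{1/3}.$$

We also need the Taylor coefficient of the incompressible part of the flow. Given $(\psi,u)$, let $\phi$ solve
$$\Delta\phi=\operatorname{div}u,\qquad \phi|_{\Gamma_t}=0,\qquad\partial_3\phi|_{\Gamma_b}=0,$$
and put $w=u-\nabla\phi$. Let $p^{\rm in}$ solve $-\Delta p^{\rm in}=\operatorname{tr}(\nabla w)^2$, with $p^{\rm in}|_{\Gamma_t}=\sigma\mathcal H$ and $\partial_3p^{\rm in}|_{\Gamma_b}=-g$. We set $\mathfrak a=-\partial_3p^{\rm in}|_{\Gamma_t}$.

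### 1.4. The main theorems

**Theorem 1.1 (Uniform estimates).** *Let $\Sigma=\mathbb R^2$ or $\mathbb T^2$. For every $s$ there is an integer $S$ such that, for every $M\ge1$, there are $T,\lambda_0,C>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $0<\sigma\le1$. Let $(\psi_0,u_0,\check h_0)\in H^\infty$ be compatible up to order $S$, and assume:*

- **(H1)** $|\psi_0|_{L^\infty}\le\frac12$ *and* $|\psi_0|_S+\|u_0\|_S\le M$;
- **(H2)** $\|\operatorname{div}u_0\|_{S-1}+\lambda\|\Delta h_0+\operatorname{tr}(\nabla u_0)^2\|_{S-2}\le M\delta_*|\log\lambda|$;
- **(H3)** $\sigma\ge1/M$, *or* $\mathfrak a|_{t=0}\ge1/M$.

*Then the solution of (1.1) exists on $[0,T]$, and on this interval*
$$\|u\|_s+\|\lambda\check h\|_s+|\psi|_s+\sqrt\sigma|\psi|_{s+1}\le C,\qquad\|\operatorname{div}u\|_6+\lambda\|D_t\operatorname{div}u\|_6\le C\delta_*|\log\lambda|.$$

The second term in (H2) is the norm of $\lambda D_t\operatorname{div}u$ at $t=0$. We impose no sign condition on the compressible Taylor coefficient $-\partial_3h$. It may be large and change sign.

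**Corollary 1.2 (Incompressible and zero-surface-tension limits).** *Take a sequence of such data with $s\ge18$, $M$ fixed, $\lambda\to0$ and $\sigma\to\sigma_0\in[0,1]$. Along a subsequence, $(\psi,u\circ\Phi)$ converges in $C([0,T];H^{s-1}_{\rm loc})$ to a solution of the incompressible problem with surface tension $\sigma_0$.*

Appendix B shows that every smooth incompressible datum satisfying (H1) and (H3) is a limit of data covered by Theorem 1.1.

**Theorem 1.3 (Instability above the threshold).** *Let $\Sigma=\mathbb T^2$. There is an integer $s_0$ with the following property. Let $(\lambda,\sigma,\delta)$ run through a sequence with $\lambda\to0$, $\sigma\in(0,1]$ and*
$$\frac{\delta}{\delta_*|\log\lambda|}\to\infty.$$
*Then there are times $t_\lambda\to0$ and data, compatible to all orders, such that:*

1. *$\psi_0\in[0,\frac12]$ is constant, $\check h_0=g\psi_0$, and $u_0$ is compactly supported in $\Omega_0$. For every $S$, the norm $\|u_0\|_S$ is $O(\delta)$ and tends to $0$.*
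2. *For every $K$ and all small $\lambda$, there is no solution on $[0,t_\lambda]$ with $\|u\|_{s_0}+|\psi|_{s_0}\le K$.*

These data satisfy (H1) and (H3), and the left side of (H2) is $O(\delta)$. Hence, on $\mathbb T^2$, **uniform estimates hold for all data of acoustic amplitude $\delta$ if and only if $\delta=O(\delta_*|\log\lambda|)$.**

**Remark 1.4.** Three cases are worth recording, with optimality understood on $\mathbb T^2$.

- For fixed $\sigma$ the threshold is $\lambda^{2/3}|\log\lambda|$. Thus even $\partial_tu(0)$ may be unbounded, but ill-prepared data are excluded.
- Well-prepared data are admissible exactly when $\sigma\gtrsim\lambda|\log\lambda|^{-3}$.
- For $\sigma\le\lambda^4$ the threshold is $\lambda^2|\log\lambda|$. In this range the requirement $\partial_t^2u(0)=O(1)$ is minimal up to the logarithm.

**Remark 1.5 (Limitations).** Theorem 1.1 needs $S$ much larger than $s$, whereas [LZ] works at the $H^4$–$H^5$ level without loss of derivatives. Theorem 1.3 is proved only in the periodic case. On $\mathbb R^2$ sound waves disperse, and we do not claim that the threshold is optimal there.

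### List of notations

- $Z=\lambda D_t$, $f^{(j)}=Z^jf$, $q=\lambda\check h$ and $d=\operatorname{div}u$.
- $k_*=1/\delta_*$. Considering the cases $\sigma\le\lambda^4$ and $\sigma\ge\lambda^4$ separately gives
$$\delta_*\lambda^{-2}\approx1+\sigma k_*^2,\qquad\lambda^2\le\delta_*\le2\lambda^{2/3}.\tag{1.2}$$
- $\mathbf n$ is the outer unit normal, $\bar u=(u_1,u_2)$, and $\langle\cdot,\cdot\rangle$ is the $L^2(\Sigma)$ pairing.
- $T_a$ is the paradifferential operator on $\Sigma$ with symbol $a$. For the trace of a vector field $f$, we write $T_N\cdot f=f_3-T_{\nabla\psi}\cdot\bar f$.

## 2. An overview of the methodology

### 2.1. The origin of the threshold

This subsection is heuristic and is not used in the proofs. A sound wave of amplitude $\delta$ shakes the surface vertically. A short surface wave with wave number $k$ then obeys a Mathieu equation,
$$\ddot\psi_k+k\Big(g+\sigma k^2+\frac\delta\lambda\cos\frac{\nu t}\lambda\Big)\psi_k\approx0.$$
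Resonance occurs when $k(g+\sigma k^2)\approx\lambda^{-2}$, that is, when $k\approx k_*$. The growth rate is $\delta k_*=\delta/\delta_*$. This is the Faraday instability analysed by Benjamin and Ursell [BU], which also underlies ultrasonic atomization [La].

Smooth data have size $O(\lambda^m)$ at frequency $k_*$, with $m$ as large as the regularity allows. They can therefore tolerate a growth rate $O(|\log\lambda|)$, and no more.

### 2.2. The uniform estimates

We measure the acoustic waves by powers of $\lambda D_t$, as in the fixed-domain theory [MS, A], using a version of Alinhac's good unknown [Al]. The critical term is $\int_\Sigma\partial_ta\,\Psi^2$, where $a=-\partial_3h$ and $\Psi$ is a normal displacement. It is usually handled by assuming that $\partial_ta$ is bounded. We instead split $\Psi$ at frequency $k_*$ and use its small $H^{-1/2}$ norm below that frequency.

For the surface we use the pressure decomposition of [SZ, LZ] and the paralinearization of [AM, ABZ1]. The acoustic velocity is removed from the unknown below frequency $k_*$ and kept above it.

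The top-order norms then grow at most like $\lambda^{-CT}$. The norms three derivatives lower stay bounded.

### 2.3. The instability

We perturb a one-dimensional sound wave by a tiny wave with resonant wave number. If the solution stayed bounded in $H^{s_0}$, the nonlinear terms would be negligible by interpolation, and the resonant mode would grow without bound. The passage from linear to nonlinear growth is in the spirit of [GS, Gr].

## 3. Bootstrap assumptions and elliptic estimates

In Sections 3–6 we put $\delta=\delta_*|\log\lambda|$. It suffices to treat $s\in3\mathbb N$ with $s\ge18$. Set
$$s_1=s+3,\qquad\ell=10s_1^2,\qquad L=2\ell-1,$$
and consider the solution with $\mathsf E_L$ finite. By (H1) and (H3), there is $M_1=M_1(M)$ with $\mathfrak a+M_1\sigma\ge1/M$ at $t=0$.

### 3.1. The energy functionals

Let $\eta(t,\cdot):\Omega\to\Omega_t$ be the flow map, with $\eta(0)=\Phi(0)$. Put $F=\nabla\eta$, $\rho_*=\rho\det F$ and $B=\rho_*F^{-1}$. The function $\rho_*$ is independent of $t$. In Lagrangian coordinates $Z=\lambda\partial_t$ and $\eta^{(i)}=\lambda u^{(i-1)}$.

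For $\ell\le m\le L$ define
$$X_m=\sum_{i=\ell}^m\binom miB^{(m-i)}\eta^{(i)},\qquad\Psi_m=(X_m)_3\big|_{y_3=0}.\tag{3.1}$$
The third component of $X_m$ vanishes on the bottom. The functionals are
$$\mathcal E_r=\|u\|_r+|\psi|_r+\sqrt\sigma|\psi|_{r+1},$$
$$\mathcal A_n=1+\delta^{-1}\sum_{m=\ell}^n\Big(\|u^{(m)}\|_0+\|q^{(m)}\|_0+|\Psi_m|_0+\sqrt\sigma|\Psi_m|_1\Big),\qquad\Theta(t)=\sup_{[0,t]}(\mathcal E_{s_1}+\mathcal A_L).$$
We assume on $[0,T]$ that
$$\mathcal E_s+\mathcal A_{\ell+7}\le K,\qquad\Theta\le\lambda^{-1/10}.\tag{3.2}$$

The constant $C_0$ depends on $M$ but not on $K$. The constant $C$ and those implicit in $\lesssim$ may depend on $K$. Both $T$ and $\lambda$ are small in terms of $K$, and $o(1)$ denotes a quantity bounded by $C\lambda^c$ with $c>0$. Note that $\delta\Theta k_*^{1/2}=o(1)$.

Integrating $\partial_t\eta=u\circ\eta$ gives
$$\|\eta-\eta(0)\|_{H^s}\lesssim T,\qquad\|\eta-\mathrm{Id}\|_{H^{s_1}}\lesssim1+\int_0^t\Theta.\tag{3.3}$$
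Thus $|\psi|_{L^\infty}\le1$, $\eta$ is a diffeomorphism, and $\rho$ stays close to $1$.

Sobolev norms computed with $\eta$ and with $\Phi$ are equivalent up to order $s$. Up to order $s_1$ they are equivalent modulo an additive term $\Theta\|f\|_4$. We use Moser's product and composition inequalities without comment. They make all estimates below linear in $\Theta$.

### 3.2. The differentiated equations and the initial bounds

From (1.1),
$$Zu=-\nabla q,\qquad d=-\mathfrak e'\,(q^{(1)}-\lambda^2gu_3),\qquad\Delta q=\lambda^{-1}Z^2\mathfrak e(\lambda q-\lambda^2gx_3)-\lambda\operatorname{tr}(\nabla u)^2.\tag{3.4}$$
Moreover, $q=\lambda(\beta+g\psi)$ on $\Gamma_t$ and $\partial_3q=0$ on $\Gamma_b$. Since $[Z,\nabla]=-\lambda(\nabla u)^\top\nabla$, we have for $j\ge1$
$$
\begin{gathered}
u^{(j+1)}=-\nabla q^{(j)}+R_j',\qquad\Delta q^{(j)}=\mathfrak e'q^{(j+2)}+R_j,\\
q^{(j)}|_{\Gamma_t}=\lambda\beta^{(j)}+\lambda^2gu_3^{(j-1)},\qquad\partial_3q^{(j)}|_{\Gamma_b}=(R_j')_3.
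\end{gathered}\tag{3.5}
$$
Here $R_j'$ is a sum of terms $\lambda\nabla u^{(i)}\nabla q^{(i')}$ with $i+i'<j$. The remainder $R_j$ is a sum of terms of the following types, with bounded smooth coefficients:

- $\lambda\nabla^2u^{(i)}\nabla q^{(i')}$ and $\lambda\nabla u^{(i)}\nabla^2q^{(i')}$, with $i+i'<j$;
- $\lambda q^{(i)}q^{(i')}$, with $1\le i,i'\le j+1$;
- $\lambda\nabla u^{(i)}\nabla u^{(i')}$, with $i+i'=j$.

Both remainders also contain terms that carry a factor $\lambda^2$ and have no more derivatives. Thus every term is $\lambda$ times a product in which one factor is $\lambda$, or a derivative of some $q^{(i)}$, or a derivative of some $u^{(i)}$ with $i\ge1$.

**Lemma 3.1.** *If $S$ is large enough, then at $t=0$,*
$$\|q\|_{s_1+4}\le C_0(\lambda+\delta),\qquad\|q^{(j)}\|_{s_1+3}+\|u^{(j+1)}\|_{s_1+3}\le C_0\delta\quad(1\le j\le L).$$

*Proof.* We have $\Delta q=-Zd-\lambda\operatorname{tr}(\nabla u)^2$. Hence (H2) and the elliptic estimate give $q=O(\lambda+\delta)$ in $H^{S-2}$. By (H2) and (3.4), $q^{(1)}$ and $q^{(2)}$ are $O(\delta)$.

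Now solve (3.5) successively for $u^{(j+1)}$ and $q^{(j+2)}$. The remainders are $O(\lambda^2+\lambda\delta)=O(\delta)$, and each step loses a fixed number of derivatives. ∎

### 3.3. Interpolation in time

**Lemma 3.2.** *We have*
$$\|(u^{(j)},q^{(j)})\|_8\lesssim1\quad(j\le\ell+9),\qquad\|(u^{(j)},q^{(j)})\|_{s_1-1/2}\lesssim\Theta\quad(j\le s_1+2),$$
$$\|q\|_s\lesssim1,\qquad\|q\|_{s_1}+\lambda\sigma|\psi|_{s_1+3/2}\lesssim\Theta.$$

*Proof.* By (3.2), $\|(u^{(L)},q^{(L)})\|_0\le\delta\Theta\le1$. Apply Lemma A.1 in Lagrangian coordinates, using Lemma 3.1. This bounds $u^{(j)}$ by $C$ in $H^r$ for $r<s(1-j/L)$, and by $C\Theta$ in $H^r$ for $r<s_1(1-j/L)$.

The relation $\nabla q=-u^{(1)}$ and the boundary value of $q$ then bound $\|q\|_s$ and $\|q\|_{s_1}$. So Lemma A.1 applies to $q$ as well.

Finally, $\lambda\sigma|\mathcal H|_{s_1-1/2}\lesssim\|q\|_{s_1}+\Theta$. The last bound follows because the mean curvature operator is elliptic. ∎

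### 3.4. Spatial regularity of the acoustic waves

**Lemma 3.3.** *We have*
$$\|q\|_6\lesssim\lambda+\delta,\qquad\|q^{(j)}\|_6+\|u^{(j+1)}\|_5\lesssim\delta\quad(1\le j\le\ell+1),\tag{3.6}$$
$$\|(d,Zd)\|_6\lesssim\delta,\qquad\|(d,Zd)\|_{s_1-1/2}\lesssim\delta\Theta.\tag{3.7}$$

*Proof. Step 1: low norms.* Let $Y$ be the maximum of $\|q^{(j)}\|_r$ over $j\ge1$, $r\in\{0,2,4,6\}$ and $j+r\le\ell+7$. By (3.4) and (A.1), $\|q\|_6\lesssim\lambda+Y$.

Fix such a pair $(j,r)$ with $r\ge2$. Then $\|u^{(i)}\|_{r-1}\lesssim\lambda+Y$ for $1\le i\le j$. Bounding all other factors by Lemma 3.2, we get
$$\|R_j\|_{r-2}+\|R_j'\|_{r-1}\lesssim\lambda^2+\lambda Y.$$
The function $\beta$ depends on two tangential derivatives of $\eta$, and $\|\eta^{(i)}\|_8\lesssim\lambda$ for $1\le i\le j$. Hence $|q^{(j)}|_{r-1/2}\lesssim\lambda^2$. By (A.1),
$$\|q^{(j)}\|_r\lesssim\|q^{(j+2)}\|_{r-2}+\lambda^2+\lambda Y.$$

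Iterate this inequality. When $r=0$ and $j<\ell$, use $\|q^{(j)}\|_0\le\|q^{(j)}\|_2$ and continue. The iteration ends at a norm $\|q^{(j)}\|_0$ with $\ell\le j\le\ell+7$, which is at most $K\delta$. Thus $Y\lesssim\delta+\lambda Y$. This proves (3.6) and the first bound in (3.7).

*Step 2: the boundary value at high order.* Let $f=\lambda\beta$, in Lagrangian coordinates. Then $|f|_{s_1-1}\lesssim\lambda\sqrt\sigma\,\Theta$, and Lemma 3.2 gives $|f|_{s_1-1/2}\lesssim\Theta$. Therefore
$$|f|_{s_1-7/8}\lesssim(\lambda\sqrt\sigma)^{3/4}\Theta.$$
Also $|f^{(\ell)}|_0\lesssim1$, and $|f^{(i)}(0)|_{s_1}\lesssim\lambda\sigma$ for $i<\ell$. For $j\le s_1$ we have $j/\ell\le1/(10s_1)$. So Lemma A.1 with $n=\ell$ gives
$$|\lambda\beta^{(j)}|_{s_1-1}\lesssim(\lambda\sqrt\sigma)^{2/3}\Theta\le\delta\Theta.$$

*Step 3: high norms.* Let $Y'$ be the supremum of $\|q^{(j)}\|_r$ over $j\ge1$, $2\le r\le s_1-\frac12$ and $j+r\le s_1+2$. We repeat Step 1, with the second bound of Lemma 3.2 for high norms and (3.6) for low norms.

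First, $\|q\|_r$ and $\|u^{(i)}\|_{r-1}$, for $1\le i\le j$, are bounded by $C(\lambda+\delta)\Theta+CY'$. Then Step 2 and (A.1) give
$$\|q^{(j)}\|_r\lesssim\|q^{(j+2)}\|_{r-2}+\delta\Theta+\lambda Y'.$$
The iteration ends at some $r\le6$, where (3.6) applies. Thus $Y'\lesssim\delta\Theta$, and (3.4) gives the second bound in (3.7). ∎

### 3.5. Decomposition of the enthalpy

Write $\check h=P+h'$, where
$$\Delta P=-\operatorname{tr}(\nabla u)^2,\quad P|_{\Gamma_t}=\beta+g\psi,\qquad\Delta h'=-D_td,\quad h'|_{\Gamma_t}=0,$$
and $\partial_3P=\partial_3h'=0$ on $\Gamma_b$. On $\Gamma_t$ put $a=-\partial_3h$ and $a_P=g-\partial_3P$.

**Lemma 3.4.** *We have*
$$\|\phi\|_6+\lambda\|h'\|_6\lesssim\delta,\qquad\|\phi\|_{s_1}+\|\nabla h'+D_t\nabla\phi\|_{s_1-1}\lesssim\delta\Theta,\tag{3.8}$$
$$|\partial_t\mathfrak a|_{C^2}\lesssim1,\quad|a_P-\mathfrak a|_{C^1}\lesssim\delta,\quad|a-\mathfrak a|_{C^1}\lesssim\frac\delta\lambda,\quad|\partial_t(a-\mathfrak a)|_{L^\infty}\lesssim\frac\delta{\lambda^2}.\tag{3.9}$$
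*Moreover, $\mathfrak a+M_1\sigma\ge1/(2M)$ and $|\psi|_{s-2}+\|u\|_{s-2}+|\mathfrak a|_{C^2}\le C_0$.*

*Proof.* The bounds on $\phi$ and $h'$ follow from (3.7) and (A.1). The function $\varpi=h'+D_t\phi$ satisfies
$$\Delta\varpi=\Delta u\cdot\nabla\phi+2\nabla u:\nabla^2\phi,\qquad\varpi|_{\Gamma_t}=0,\qquad\partial_3\varpi|_{\Gamma_b}=\partial_3u\cdot\nabla\phi.$$
Hence $\|\varpi\|_{s_1}\lesssim\delta\Theta$. Since $\nabla h'+D_t\nabla\phi=\nabla\varpi-(\nabla u)^\top\nabla\phi$, this proves (3.8).

Next,
$$D_tw+\nabla P=-(\nabla h'+D_t\nabla\phi).\tag{3.10}$$
Therefore $\partial_t\psi$ and $\partial_t(w\circ\Phi)$ are bounded in $H^{s-2}$. Differentiating the elliptic problem for $p^{\rm in}\circ\Phi$ in time bounds $\partial_t\mathfrak a$. The last assertions of the lemma follow for small $T$.

The source and the boundary value of $P-gx_3-p^{\rm in}$ are $O(\delta)$, because $u-w=\nabla\phi$ and $\beta-\sigma\mathcal H=O(\lambda^2)$. This bounds $a_P-\mathfrak a$. Finally, $a-a_P=-\partial_3h'$ and $D_ta=\lambda^{-2}u_3^{(2)}$. So the remaining bounds follow from (3.8) and (3.6). ∎

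## 4. Energy estimates for the acoustic waves

In this section we work in Lagrangian coordinates, and $\nabla$ and $\operatorname{div}$ act on $y$. Put
$$\mathbf A=\partial_t^2\eta+ge_3=-\nabla_xh,\qquad\mathbf m=\rho_*^{-1}F^\top F,\qquad\mathfrak c=p'(\rho)/\rho_*\approx\lambda^{-2}.$$
Lemmas 3.2 and 3.3 give
$$
\begin{gathered}
\|\eta^{(i)}\|_8\lesssim\lambda\quad(1\le i\le\ell+3),\qquad\|\eta^{(i)}\|_5\lesssim\lambda\delta\quad(3\le i\le\ell+3),\qquad\|\mathbf A\|_{W^{2,\infty}}\lesssim1+\delta/\lambda,\\
\|\mathbf A^{(i)}\|_5+\|\mathfrak c^{(i)}\|_5+\lambda^{-2}\|\rho^{(i)}\|_5\lesssim\delta/\lambda\quad(1\le i\le\ell+1).
\end{gathered}\tag{4.1}
$$
Also $\|u^{(j)}\|_0\lesssim\delta\mathcal A_m$ for $2\le j\le m$.

**Proposition 4.1.** *We have $\mathcal A_{\ell+7}^2\le C_0+CT$ and $\mathcal A_L(t)^2\le C_0+C|\log\lambda|\int_0^t\Theta^2$.*

### 4.1. The good unknowns

Regard $h=h(\rho_*/\det F)$ and $\beta$ as functions of the derivatives of $\eta$. Denote their linearizations in a direction $\xi$ by $h_\eta\xi$ and $\beta_\eta\xi$. Since $h_\eta\xi=-p'(\rho)\operatorname{div}_x\xi$, Piola's identity gives
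$$h_\eta\xi+\mathbf A\cdot\xi=-\mathfrak c\operatorname{div}(B\xi).\tag{4.2}$$

On the surface, $\xi\cdot\mathbf n=\varkappa(B\xi)_3$ with $\varkappa=(\rho|\partial_1\eta\times\partial_2\eta|)^{-1}$. The variation of the mean curvature is
$$-(\Delta_\Gamma+|II|^2)(\xi\cdot\mathbf n)+\xi\cdot\nabla_\Gamma\mathcal H,$$
and $\nabla_\Gamma h=\sigma\rho^{-1}\nabla_\Gamma\mathcal H$. Hence the tangential part of $\xi$ cancels, and
$$\beta_\eta\xi+\mathbf A\cdot\xi=\mathcal P\,(B\xi)_3.\tag{4.3}$$
Here $\mathcal P$ is the symmetric operator defined by
$$\langle\mathcal P\Psi,\Psi'\rangle=\int_{\Gamma_t}\sigma\nabla_\Gamma(\varkappa\Psi)\cdot\nabla_\Gamma(\varkappa\Psi')+(\rho\,\mathbf A\cdot\mathbf n-\sigma|II|^2)\varkappa^2\Psi\Psi'\,dS.$$
By (4.1), for $1\le i\le\ell$,
$$|\langle\mathcal P^{(i)}\Psi,\Psi'\rangle|\lesssim\lambda\sigma|\Psi|_1|\Psi'|_1+(\delta/\lambda)|\Psi|_0|\Psi'|_0.\tag{4.4}$$

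Let $\ell\le m\le L$. Since $m<2\ell$, each term in Faà di Bruno's formula for $h^{(m)}$ has at most one factor $\eta^{(i)}$ with $i\ge\ell$. Therefore
$$h^{(m)}=\sum_{i=\ell}^m\binom mi(h_\eta)^{(m-i)}\eta^{(i)}+\mathfrak r_m,$$
and the same holds for $\beta$ with a remainder $\mathfrak r'_m$.

Each remainder term has at least two factors $\eta^{(i)}$, with $1\le i<\ell$ and with indices adding up to $m$. Either one index is at least $3$, or there are at least four factors. By (4.1), the product is $O(\lambda^2\delta)$ in both cases. The derivatives of $h$ with respect to $F$ are $O(\lambda^{-2})$, so
$$\|(\mathfrak r_m,Z\mathfrak r_m)\|_0\lesssim\delta,\qquad|(\mathfrak r'_m,Z\mathfrak r'_m)|_0\lesssim\lambda^2\delta.\tag{4.5}$$

Define the good unknown
$$Q_m=h^{(m)}+\sum_{i=\ell}^m\binom mi\mathbf A^{(m-i)}\cdot\eta^{(i)}.$$
The operator identities (4.2) and (4.3) hold for all $t$, so we may differentiate them in time. Regrouping by the Leibniz rule gives
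$$Q_m=-\mathfrak c\operatorname{div}X_m+G_m,\qquad G_m=\mathfrak r_m-\sum_{l=\ell}^{m-1}\binom ml\mathfrak c^{(m-l)}\operatorname{div}X_l,\tag{4.6}$$
$$Q_m|_{y_3=0}=\mathcal P\Psi_m+G_m',\qquad G'_m=\mathfrak r'_m+\sum_{l=\ell}^{m-1}\binom ml\mathcal P^{(m-l)}\Psi_l.\tag{4.7}$$
We also have, for $\ell\le l<L$,
$$ZX_l=X_{l+1}-\binom l{\ell-1}B^{(l+1-\ell)}\eta^{(\ell)},\tag{4.8}$$
and the last term is $O(\lambda^2\delta)$ in $H^4$.

Next apply $Z^m$ to $F^\top\mathbf A+\nabla h=0$. For $i\ge\ell$ write
$$(\nabla\eta^{(i)})^\top\mathbf A^{(m-i)}=\nabla(\eta^{(i)}\cdot\mathbf A^{(m-i)})-(\nabla\mathbf A^{(m-i)})^\top\eta^{(i)}.$$
The gradient terms form part of $\nabla Q_m$. The last term has norm $\lesssim(1+\delta/\lambda)\lambda\delta\mathcal A_m$.

For $1\le i<\ell$, use $\|\nabla\eta^{(i)}\|_{L^\infty}\lesssim\lambda$ and $\mathbf A^{(m-i)}=\lambda^{-1}u^{(m-i+1)}$. Also, (3.1) gives $\partial_t^2X_m=B\mathbf A^{(m)}+O_{L^2}(\delta\mathcal A_m)$, and $\mathbf mB=F^\top$. We obtain
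$$\mathbf m\,\partial_t^2X_m+\nabla Q_m=f_m,\qquad\|f_m\|_0\lesssim\delta\mathcal A_m.\tag{4.9}$$

### 4.2. The normal displacement

From (3.1), and from (4.6) by induction on $m$,
$$\|\partial_tX_m-Bu^{(m)}\|_0+\|\lambda\mathfrak c\operatorname{div}X_m+q^{(m)}\|_0=o(1)\,\delta\mathcal A_m.\tag{4.10}$$
In particular, the normal trace theorem gives
$$|\Psi_m|_{-1/2}\lesssim\|X_m\|_0+\|\operatorname{div}X_m\|_0\lesssim\lambda\delta\mathcal A_m.$$
Splitting at frequency $k_*$ and using (1.2), we obtain the key bound
$$|\Psi_m|_0^2\lesssim k_*|\Psi_m|_{-1/2}^2+\frac{|\Psi_m|_0^2+\sigma|\Psi_m|_1^2}{1+\sigma k_*^2}\lesssim\lambda^2k_*\,\delta^2\mathcal A_m^2.\tag{4.11}$$

For $m\le\ell+7$ we have a better bound. Interpolating $u^{(i)}$ between $L^2$ and $H^8$ gives
$$|\Psi_m|_0\lesssim\lambda\sum_{i=\ell-1}^{\ell+6}\|u^{(i)}\|_1\lesssim\lambda\delta^{7/8}.\tag{4.12}$$

### 4.3. Proof of Proposition 4.1

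Let
$$E_m=\tfrac12\int_\Omega\Big(\mathbf m\,\partial_tX_m\cdot\partial_tX_m+\mathfrak c(\operatorname{div}X_m)^2-2G_m\operatorname{div}X_m\Big)+\tfrac12\langle\mathcal P\Psi_m,\Psi_m\rangle+\langle G'_m,\Psi_m\rangle.$$
Test (4.9) with $\partial_tX_m$ and use (4.6) and (4.7). With dots denoting $\partial_t$, this gives
$$\dot E_m=\int_\Omega\Big(f_m\cdot\dot X_m+\tfrac12\dot{\mathbf m}\dot X_m\cdot\dot X_m+\tfrac12\dot{\mathfrak c}(\operatorname{div}X_m)^2-\dot G_m\operatorname{div}X_m\Big)+\big\langle\tfrac12\dot{\mathcal P}\Psi_m+\dot G'_m,\Psi_m\big\rangle.$$

For $m=L$, the system (4.6), (4.7), (4.9) is understood weakly. It is a second-order equation with symmetric forms that are Lipschitz in time, on the space of fields with $X,\operatorname{div}X\in L^2$, $\Psi\in H^1$ and $X_3=0$ on the bottom. The energy identity and the continuity of $\mathcal A_L$ follow by mollification in time, as in [LM, Ch. 3, §8].

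By (4.1), (4.5) and (4.8), $\|(G_m,ZG_m)\|_0\lesssim\delta\mathcal A_m$. Together with (4.4), this yields
$$\dot E_m\lesssim\delta^2\mathcal A_m^2+\delta\lambda^{-2}\sum_{l=\ell}^m|\Psi_l|_0^2.\tag{4.13}$$
By (4.11), the right side is $\lesssim|\log\lambda|\,\delta^2\mathcal A_m^2$. For $m\le\ell+7$ it is $\lesssim\delta^2$, by (4.12).

It remains to prove coercivity. By (3.9),
$$\mathbf A\cdot\mathbf n=|N|a+O(\sigma)=|N|(\mathfrak a+M_1\sigma)+O(\sigma+\delta/\lambda).$$
By (4.11), $(\sigma+\delta/\lambda)|\Psi_l|_0^2=o(1)\delta^2\mathcal A_l^2$. The terms of $E_m$ containing $G_m$ or $G'_m$ are therefore $o(1)\delta^2\mathcal A_m^2$. Using (4.10) and Lemma 3.4, we get
$$\delta^2\mathcal A_n^2\le C_0\Big(\delta^2+\sum_{m=\ell}^nE_m\Big).$$
Finally, $E_m(0)\le C_0\delta^2$ by Lemma 3.1. Integrating (4.13) completes the proof. ∎

## 5. Uniform estimates for the free surface

**Proposition 5.1.** *We have $\mathcal E_s^2\le C_0+CT$ and $\mathcal E_{s_1}(t)^2\le C+C|\log\lambda|\int_0^t\Theta^2$.*

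Throughout this section $r\in\{s,s_1\}$. We put $\varepsilon_s=1$ and $\varepsilon_{s_1}=|\log\lambda|\,\Theta$.

### 5.1. Paralinearization of the surface equations

Let $\Pi$ be a smooth Fourier cutoff to $|\xi|\lesssim k_*$, equal to $1$ for $|\xi|\le k_*$. Let $\Pi^c=1-\Pi$, and define
$$\mathfrak D=\partial_t+T_{\bar u}\cdot\nabla,\qquad\mathsf v=T_N\cdot\nabla\phi,\qquad W=T_N\cdot u-\Pi\mathsf v.$$
Let $\Lambda$ be the symbol of the Dirichlet-to-Neumann operator, recalled in Appendix A. Write $\operatorname{Sym}A=\frac12(A+A^*)$, and define
$$\mathsf G=\operatorname{Sym}(T_\Lambda T_{1/\rho}),\qquad\mathsf H=\operatorname{Sym}\big(-\operatorname{div}T_{|N|^{-1}I-|N|^{-3}\nabla\psi\otimes\nabla\psi}\nabla\big),$$
$$\mathsf B=T_\Lambda T_{\mathfrak a+M_1\sigma}+\Pi^cT_\Lambda T_{a-\mathfrak a}.$$

**Lemma 5.2.** *We have*
$$\mathfrak D\psi=W+f_1,\qquad\mathfrak DW+\sigma\mathsf G\mathsf H\psi+\mathsf B\psi=f_2,$$
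*where $|f_1|_r+\sqrt\sigma|f_1|_{r+1}+|f_2|_{r-1/2}\lesssim\varepsilon_r$.*

*Proof. Step 1: the acoustic terms.* Apply Lemma A.2 to $\phi$ and $h'$, at level $s_1$. By (3.7) and (3.8),
$$|\mathsf v|_{s_1-1}+\sqrt\sigma|\mathsf v|_{s_1}\lesssim\delta\Theta,\qquad|T_N\cdot\nabla h'-T_\Lambda T_{a-a_P}\psi|_{s_1}\lesssim(\delta/\lambda)\Theta.\tag{5.1}$$
The operator $[\mathfrak D,T_N]$ has order zero. So Bony's decomposition gives, for a vector field $f$ and $r'>0$,
$$|\mathfrak D(T_N\cdot f)-T_N\cdot D_tf|_{r'}\lesssim|f|_{r'}+|\bar u|_{r'}|f|_{C^1}.\tag{5.2}$$
Taking $f=\nabla\phi$ and using (3.8), we get
$$|\mathfrak D\mathsf v+T_N\cdot\nabla h'|_{s_1-3/2}\lesssim\delta\Theta.\tag{5.3}$$

*Step 2: the first equation.* The kinematic condition gives $\mathfrak D\psi=T_N\cdot u-R(\bar u,\nabla\psi)$, where $R$ is Bony's remainder. This remainder is $O(\mathcal E_r)$ in $H^{r+1}$.

The other part of $f_1$ is $\Pi\mathsf v$. By (5.1), its norm is $\lesssim k_*\delta\Theta=\varepsilon_{s_1}$ when $r=s_1$, and $\lesssim\delta\Theta\le1$ when $r=s$.

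*Step 3: the second equation.* By (5.2) with $f=u$, we have, modulo $O(\mathcal E_r)$ in $H^{r-1/2}$,
$$\mathfrak DW=-T_N\cdot\nabla P-\Pi^cT_N\cdot\nabla h'-\Pi(\mathfrak D\mathsf v+T_N\cdot\nabla h')-[\mathfrak D,\Pi]\mathsf v.$$
Lemma A.2 at level $r-\frac12$ gives $T_N\cdot\nabla P=T_\Lambda\beta+T_\Lambda T_{a_P}\psi+O(\mathcal E_r)$. By Bony's paralinearization theorem,
$$T_\Lambda\beta=\sigma T_\Lambda T_{1/\rho}\mathsf H\psi+O(\mathcal E_r).$$

The operator $T_\Lambda-T_\Lambda^*$ has order $-1$, and $1/\rho-1=O(\lambda^2)$ in $C^2(\Sigma)$. Hence replacing $T_\Lambda T_{1/\rho}$ by $\mathsf G$ costs
$$\sigma|\psi|_{r+1/2}+\lambda^2\sigma|\psi|_{r+3/2}\lesssim\mathcal E_r+\lambda\Theta,$$
by Lemma 3.2. Adding $M_1\sigma T_\Lambda\psi$ to both sides costs $O(\mathcal E_r)$.

The remaining errors are of two kinds. The low-frequency errors are
$$\Pi(\mathfrak D\mathsf v+T_N\cdot\nabla h'),\qquad[\mathfrak D,\Pi]\mathsf v,\qquad\Pi T_\Lambda T_{a_P-\mathfrak a}\psi.$$
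They have frequencies $\lesssim k_*$. By (5.1), (5.3) and (3.9), they are $O(\delta\Theta)$ in $H^{s_1-3/2}$. Hence they are $O(\varepsilon_r)$ in $H^{r-1/2}$.

The high-frequency error is $\Pi^c(T_N\cdot\nabla h'-T_\Lambda T_{a-a_P}\psi)$. By (5.1), its $H^{r-1/2}$ norm is
$$\lesssim k_*^{r-s_1-1/2}(\delta/\lambda)\Theta\lesssim k_*^{r-s_1}|\log\lambda|\,\Theta\lesssim\varepsilon_r,$$
because $\delta_*^{3/2}\lesssim\lambda$. ∎

### 5.2. Proof of Proposition 5.1

As in [SZ], we use a multiplier built from the principal operator. Define $m\in\mathbb N$ by $3m+3=2r$, and let $\mathsf Q=\mathsf H(\mathsf G\mathsf H)^m$. Both $\mathsf Q$ and $\mathsf Q\mathsf G\mathsf H$ are exactly symmetric. They have positive elliptic principal symbols, of orders $2r-1$ and $2r+2$. Put
$$\mathfrak M_r=\langle\mathsf QW,W\rangle+\sigma\langle\mathsf Q\mathsf G\mathsf H\psi,\psi\rangle+\langle\mathsf Q\mathsf B\psi,\psi\rangle.$$

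In every pairing that contains the second term of $\mathsf B$, we may insert on both sides a cutoff $\tilde\Pi$ to $|\xi|\gtrsim k_*$. By (1.2),
$$\frac\delta{\lambda^2}|\tilde\Pi f|_r^2\lesssim|\log\lambda|\big(|f|_r^2+\sigma|f|_{r+1}^2\big),\qquad\frac\delta\lambda|\tilde\Pi f|_{r-1/2}\lesssim|\log\lambda|\,|f|_r.\tag{5.4}$$
By (3.9), that term therefore contributes only $o(1)\mathcal E_r^2$ to $\mathfrak M_r$. Gårding's inequality and Lemma 3.4 give
$$|W|_{r-1/2}^2+|\psi|_r^2+\sigma|\psi|_{r+1}^2\le C_0(\mathfrak M_r+1).\tag{5.5}$$

For each symmetric operator $A$ above, we have
$$\frac d{dt}\langle Af,f\rangle=2\langle Af,\mathfrak Df\rangle+\langle A'f,f\rangle.$$
Here $A'$ is $[\mathfrak D,A]$ plus an operator of order zero composed with $A$. So $A'$ has the same order as $A$. Its norm is controlled by the symbols of $A$ and their first time derivatives.

Now insert Lemma 5.2. The terms containing $\sigma\mathsf Q\mathsf G\mathsf H$ and $W$ cancel. Those containing $\mathsf Q\mathsf B$ and $W$ leave $\langle((\mathsf Q\mathsf B)^*-\mathsf Q\mathsf B)\psi,W\rangle$. The operator in this pairing has order $2r-1$, since the principal symbol of $\mathsf Q\mathsf B$ is real.

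Also $|W|_{r-1/2}\lesssim\mathcal E_r+o(1)$, because $|\Pi\mathsf v|_{s_1-1/2}\lesssim k_*^{1/2}\delta\Theta=o(1)$. Using (3.9), we arrive at
$$\dot{\mathfrak M}_r\lesssim(1+\mathcal E_r)\varepsilon_r+\frac\delta{\lambda^2}|\tilde\Pi\psi|_r^2+\frac\delta\lambda|\tilde\Pi\psi|_{r-1/2}|W|_{r-1/2}.$$
For $r=s_1$, (5.4) bounds the right side by $C|\log\lambda|\,\Theta^2$. For $r=s$, the last two terms are $\lesssim k_*^{-3}|\log\lambda|\,\Theta^2=o(1)$, so $\dot{\mathfrak M}_s\lesssim1$. Also $\mathfrak M_r(0)\le C_0$.

It remains to recover $u$. We have $|T_N\cdot u|_{r-1/2}\le|W|_{r-1/2}+o(1)$, and $\|d\|_{r-1}=o(1)$ by (3.7). Cauchy's formula says that $F^{-1}\operatorname{curl}u/\rho$ is constant along the flow. Hence
$$\|\operatorname{curl}u\|_{r-1}\le C_0\big(1+\|\eta-\mathrm{Id}\|_{H^r}+|\psi|_r\big).$$
The proposition follows from (A.2), (3.3) and (5.5). ∎

## 6. Uniform existence and the incompressible limit

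### 6.1. Closing the bootstrap

Propositions 4.1 and 5.1 give
$$\mathcal E_s+\mathcal A_{\ell+7}\le C_0+C\sqrt T,\qquad\Theta(t)^2\le C+C|\log\lambda|\int_0^t\Theta^2.$$
By Grönwall's inequality, $\Theta\le C\lambda^{-CT}$. Choose $K=4C_0$, then $T$ small, then $\lambda_0$ small. Both inequalities in (3.2) improve by a factor $2$.

By continuity, (3.2) holds for $t\le T$ as long as the solution exists. The estimates of Theorem 1.1 then follow from (3.2), Lemma 3.2 and (3.7).

### 6.2. Continuation of the solution

To finish the proof of Theorem 1.1, we show that (3.2) keeps $\mathsf E_L$ bounded. In this subsection, constants may depend on $\lambda$ and $\sigma$, and interior norms are Lagrangian. Let
$$I_n=\sum_{j\le n}\|(u^{(j)},q^{(j)})\|_{n-j}.$$
Lemma 3.2 bounds $I_8$. Suppose that $I_{n-1}$ is bounded, where $9\le n\le L$. Write "l.o.t." for a quantity bounded by $C(1+\|\eta-\mathrm{Id}\|_n)$.

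For $j\le n-1$, the equations and Cauchy's formula give
$$\|q^{(j)}\|_{n-j}\lesssim\|u^{(j+1)}\|_{n-j-1}+\text{l.o.t.},$$
$$\|\operatorname{div}_xu^{(j)}\|_{n-j-1}+\|\operatorname{curl}_xu^{(j)}\|_{n-j-1}\lesssim\|q^{(j+1)}\|_{n-j-1}+\text{l.o.t.}$$

For $j\le n-2$, apply $Z^{j+1}$ to $p=\sigma\mathcal H$. The leading term is $\mathbf n\cdot\Delta_\Gamma u^{(j)}$. Ellipticity of $\Delta_\Gamma$ gives
$$|\mathbf n\cdot\nabla_\Gamma u^{(j)}|_{n-j-3/2}\lesssim\|q^{(j+1)}\|_{n-j-1}+\text{l.o.t.}$$
For $j=n-1$, the norm $|\mathbf n\cdot u^{(n-1)}|_{1/2}$ is bounded by means of $\Psi_n$ if $n\ge\ell$, and by Lemma 3.2 if $n<\ell$. The norm $\|(u^{(n)},q^{(n)})\|_0$ is bounded in the same way.

The div-curl estimate and downward induction on $j$ now give
$$I_n\lesssim1+\|\eta-\mathrm{Id}\|_n\lesssim1+\int_0^tI_n.$$
Thus $I_n$ is bounded, and by induction so is $I_L$.

For $j\le L-1$, elliptic regularity for the time derivatives of $\sigma\mathcal H=p$ bounds $\partial_t^j\psi$ in $H^{L+1-j}$. For $j=L$, apply $D_t^{L-1}$ to $\partial_t\psi=u\cdot N$. The only new term is $N\cdot D_t^{L-1}u$, and it is bounded in $H^1(\Sigma)$ because $\Psi_L$ is.

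Hence $\mathsf E_L$ is bounded, and the local theory extends the solution to $[0,T]$. ∎

### 6.3. Proof of Corollary 1.2

The functions $\psi$ and $w\circ\Phi$ are bounded in $H^s$. By the proof of Lemma 3.4, their time derivatives are bounded in $H^{s-2}$. By (3.8), $u-w\to0$ in $H^s$. The Arzelà–Ascoli theorem gives a convergent subsequence.

The function $P$ is bounded in $H^{s-1}$, the right side of (3.10) tends to zero, and $\beta-\sigma\mathcal H\to0$. We may therefore pass to the limit in (3.10), in $\operatorname{div}w=0$, and in the boundary conditions. ∎

## 7. Instability above the threshold

We prove Theorem 1.3. Decreasing $\delta$ only strengthens the statement, so we assume $\delta\le\delta_*|\log\lambda|^2$. In this section $o(1)$ denotes any quantity that tends to zero along the sequence.

### 7.1. Choice of the data

The depth $b_1=b+\psi_0\in[b,b+\frac12]$ is chosen below. We translate vertically so that $\Omega_0=\mathbb T^2\times(-b_1,0)$.

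Fix a nonzero function $0\le\vartheta\in C_c^\infty(-1,0)$ and a large odd integer $n$. Put
$$\nu=\frac{n\pi}{2b_1},\qquad U(y_3)=\vartheta(y_3/b_1)\cos\nu y_3.$$
Extend $U$ evenly across $0$ and oddly across $-b_1$. The extension is $4b_1$-periodic. Let $[\,\cdot\,]$ denote the mean over a period, and let $\gamma_0=[U\cos\nu\tau]$.

As $n\to\infty$, we have $\gamma_0\to\frac12\int\vartheta$ and $\nu^{-2}[(U'')_+]\to\frac1\pi\int\vartheta$. These two quantities do not depend on $b_1$. Since $8/\pi<2.7$, we can fix $n$ so that
$$4\nu^{-2}[(U'')_+]\le2.7\,\gamma_0.\tag{7.1}$$

Put $\omega=\nu/(2\lambda)$, and impose the resonance condition
$$\omega^2=(g+\sigma k^2)\tilde\kappa,\qquad\tilde\kappa=\kappa\tanh(\kappa b_1),\qquad\kappa=\sqrt{k^2-\nu^2/4}.\tag{7.2}$$
For small $\lambda$ this determines $k\approx k_*$ as a continuous function of $b_1$. As $b_1$ ranges over $[b,b+\frac12]$, $k$ varies by at least $ck_*$. We choose $b_1$ so that $k$ is an integer.

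Let $\varphi=c_k\cosh(\kappa(y_3+b_1))\cos ky_1$, with $c_k$ chosen so that $\|\nabla\varphi\|_0=1$. Then
$$\Delta\varphi=-\lambda^2\omega^2\varphi,\qquad\partial_3\varphi|_{y_3=0}=\tilde\kappa\varphi,\qquad\partial_3\varphi|_{y_3=-b_1}=0,\qquad\|\varphi\|_0\approx k^{-1},\qquad|\varphi|_0^2\approx k^{-1}.$$
Define
$$\gamma=\gamma_0\delta k,\qquad\mu=(\gamma/|\log\lambda|)^{1/2}\to\infty,\qquad t_\lambda=2/\mu.$$
Fix a nonzero function $0\le\theta\in C_c^\infty(-2,-1)$. We take the hydrostatic density and
$$u_0=\delta U(y_3)e_3+\lambda^\mu\theta(ky_3)\nabla\varphi.$$
Near the boundary these data coincide with the state of rest, so all compatibility conditions hold. Since $\mu\to\infty$, assertion 1 holds.

Suppose that assertion 2 fails for some $K$ along a subsequence. The integer $s_0$ will be taken large, independently of the sequence.

### 7.2. Separation of the mean flow

Use Lagrangian coordinates with $\eta(0)=\mathrm{Id}$. Then $\eta$ and $\partial_t\eta$ are bounded in $H^{s_0}$, and $\eta$ is close to the identity.

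By uniqueness, the solution has the symmetries of the data. It is two-dimensional, symmetric under $y_1\mapsto-y_1$, and $2\pi/k$-periodic in $y_1$. Write
$$\eta=(y_1,y_2,\zeta(t,y_3))+\xi,$$
where $\xi$ has zero horizontal mean. All horizontal frequencies of $\xi$ are at least $k$. Hence
$$\|(\xi,\partial_t\xi)\|_8\lesssim k^{8-s_0}.\tag{7.3}$$
We denote by $\mathcal Q$ any term bounded in $H^2$ by $C\lambda^{-4}\|(\xi,\partial_t\xi)\|_8^2$. For large $s_0$ such a term is $O(\lambda^{10})$. Bars denote quantities computed from the map $(y_1,y_2,\zeta)$.

Put $v=\partial_t\zeta$ and $\bar q=\lambda(\bar h+gy_3)$. Averaging the equations horizontally gives
$$\partial_3\zeta\,\partial_tv+\lambda^{-1}\partial_3\bar q=-g(\partial_3\zeta-1)+\mathcal Q,\qquad\partial_t\bar q+\lambda^{-1}c_1\partial_3v=0,\tag{7.4}$$
with $\bar q(t,0)=\mathcal Q$ and $v(t,-b_1)=0$. Here $c_1=\mathsf p'(\bar\rho)/\partial_3\zeta$, and
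$$|\partial_3\zeta-1|\lesssim\lambda|\bar q|,\qquad|c_1-1|\lesssim\lambda^2+\lambda|\bar q|.$$

The time derivatives of the coefficients are bounded, so the $L^2$ estimate gives $\|(v,\bar q)\|_0\lesssim\delta$. We also have $\|(v,\bar q)\|_{s_0-1}\lesssim\lambda^{-1}$ and $\lambda^2\le\delta\le\lambda^{0.6}$. For large $s_0$, interpolation gives $\|(v,\bar q)\|_3\lesssim\delta\lambda^{-0.05}$.

Thus $(v,\bar q)$ solves the constant-coefficient acoustic system with an error $O(\delta\lambda^{1/2})$ in $L^2$. The exact solution of that system with the same data has velocity
$$\tfrac\delta2\big(U(y_3+t/\lambda)+U(y_3-t/\lambda)\big).$$
Its distance to $(v,\bar q)$ is $O(\delta\lambda^{1/2})$ in $L^2$. By interpolation, the distance is $O(\delta\lambda^{1/3})$ in $H^3$.

Let $a(t)=-\partial_3\bar h/\partial_3\zeta$ at $y_3=0$. Using (7.4), we conclude that
$$a=g+\frac\delta\lambda\big(U'(t/\lambda)+o(1)\big),\qquad\dot a=\frac\delta{\lambda^2}\big(U''(t/\lambda)+o(1)\big).\tag{7.5}$$
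By (1.2) and (7.2), $a+\sigma k^2=(1+o(1))\,\omega^2/k$.

### 7.3. The oscillating part

Let $X=\rho_*\bar F^{-1}\xi$, $\Psi=X_3|_{y_3=0}$ and $Q=-\bar{\mathfrak c}\operatorname{div}X$. The matrix $\bar F$ is diagonal, and
$$\partial_t(\bar{\mathbf m}\,\partial_tX)=\bar F\partial_t^2\xi-(\partial_t^2\bar F)\xi.$$
Linearizing $F^\top\mathbf A+\nabla h=0$ and the surface condition, as in (4.2) and (4.3), gives
$$\partial_t(\bar{\mathbf m}\,\partial_tX)+\nabla Q=\mathcal Q,\qquad Q|_{y_3=0}=(a-\sigma\partial_1^2)\Psi+\mathcal Q.\tag{7.6}$$
Here $\bar{\mathbf m}-I$ and $\lambda^2\bar{\mathfrak c}-1$ are $O(\lambda^2+\lambda\delta)$, and their time derivatives are $O(\delta)$.

The coefficients do not depend on $y'$. Write $X=X^1+X^2$, where $X^1$ has horizontal frequencies $\pm k$ and $X^2$ contains the higher harmonics. Define
$$E^i=\tfrac12\int\Big(\bar{\mathbf m}\dot X^i\cdot\dot X^i+\bar{\mathfrak c}(\operatorname{div}X^i)^2+|X^i|^2\Big)+\tfrac12\int_\Sigma\Big(a|\Psi^i|^2+\sigma|\partial_1\Psi^i|^2\Big),\qquad E=E^1+E^2.$$
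Interpolation gives $\|(\xi,\partial_t\xi)\|_8\lesssim E^{(1-8/s_0)/2}$. Combine this with (7.3). For large $s_0$ we get $E=o(1)$ and $\mathcal Q=O(\lambda^{10}E^{0.98})$.

The contributions of $\mathcal Q$ to the energy identity are cubic in $\|(\xi,\partial_t\xi)\|_8$, and so they are $O(E^{1.47})$. Therefore
$$\dot E^i\le\tfrac12\dot a\,|\Psi^i|_0^2+CE^i+CE^{1.47}.\tag{7.7}$$

For $i=2$, use $\frac12|\Psi^2|_0^2\le E^2/(a+\sigma k^2)$. By (7.5),
$$\frac{\dot a_+}{a+\sigma k^2}=4\delta k\nu^{-2}\big((U'')_+(t/\lambda)+o(1)\big).$$
Since $\gamma\to\infty$, $\lambda\gamma\to0$ and $E^2(0)=0$, (7.1) yields
$$E^2(t)\lesssim\int_0^te^{2.75\gamma(t-t')}E(t')^{1.47}\,dt'.\tag{7.8}$$

### 7.4. The resonant mode

Put $z_1=\omega\int X\cdot\nabla\varphi$ and $z_2=\int\bar{\mathbf m}\dot X\cdot\nabla\varphi$. Integration by parts gives
$$\omega\langle\Psi,\varphi\rangle=z_1+\omega\int\varphi\operatorname{div}X=z_1+O(k^{-1}E^{1/2}).\tag{7.9}$$
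In particular $|z_1|+|z_2|\lesssim E^{1/2}$. Testing (7.6) with $\nabla\varphi$ gives
$$\dot z_2=-(a+\sigma k^2)\tilde\kappa\langle\Psi,\varphi\rangle+\lambda^2\omega^2\int\bar{\mathfrak c}\,\varphi\operatorname{div}X+O(E^{1/2}).$$
Insert the identity in (7.9). By (7.2), the leading terms containing $\operatorname{div}X$ cancel, and what remains of them is $O(E^{1/2})$. Using (7.5), we obtain
$$\dot z_1=\omega z_2+O(E^{1/2}),\qquad\dot z_2=-\omega z_1-2\mathsf m(t)z_1+o(\gamma)E^{1/2},$$
where $\mathsf m(t)=\delta k\nu^{-1}U'(t/\lambda)$. Thus $z=(z_1+iz_2)e^{i\omega t}$ satisfies
$$\dot z=-i\mathsf m\,(z+\bar ze^{2i\omega t})+o(\gamma)E^{1/2}.$$

The periodic functions $\mathsf m$ and $\mathsf me^{2i\omega t}$ have means $0$ and $-i\gamma$. Set
$$\tilde z=z+iz\int_0^t\mathsf m\,dt'+i\bar z\int_0^t(\mathsf me^{2i\omega t'}+i\gamma)\,dt'.$$
Both integrals are $O(\lambda\gamma)=o(1)$. Writing $\tilde z=\mathsf x+i\mathsf y$, we get
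$$\dot{\mathsf x}=-\gamma\mathsf x+o(\gamma)E^{1/2},\qquad\dot{\mathsf y}=\gamma\mathsf y+o(\gamma)E^{1/2}.\tag{7.10}$$

By symmetry, $\Psi^1$ is a multiple of $\varphi|_{y_3=0}$. So (7.9) gives $|\Psi^1|_0^2\lesssim k\omega^{-2}(|\tilde z|^2+o(1)E)$. Then (7.5) and (7.7) give
$$\dot E^1\le C_1\gamma|\tilde z|^2+o(\gamma)E.\tag{7.11}$$

### 7.5. End of the proof

At $t=0$ we have $\mathsf x=0$, $\mathsf y\approx\lambda^\mu$, $E^1\approx\lambda^{2\mu}$ and $E^2=0$. Fix $C_2\ge4C_1$ with $E^1(0)\le\frac12C_2\mathsf y(0)^2$. Consider the largest initial interval on which
$$\mathsf y>0,\qquad|\mathsf x|\le\mathsf y,\qquad E^1\le C_2\mathsf y^2,\qquad E^2\le\mathsf y^2.$$

On this interval, (7.10) gives $\dot{\mathsf y}\ge0.95\gamma\mathsf y$ and $|\mathsf x|=o(1)\mathsf y$. By (7.11),
$$\frac d{dt}\frac{E^1}{\mathsf y^2}\le3C_1\gamma-1.9\gamma\frac{E^1}{\mathsf y^2},$$
so $E^1\le\frac12C_2\mathsf y^2$. Since $2.94\times0.95>2.75$, (7.8) gives $E^2\lesssim\mathsf y^{2.94}=o(1)\mathsf y^2$.

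All the bounds improve, so they hold on the whole of $[0,t_\lambda]$. Consequently
$$\mathsf y(t_\lambda)\gtrsim\lambda^\mu e^{0.95\gamma t_\lambda}=\lambda^{-0.9\mu}\to\infty.$$
This contradicts $\mathsf y\lesssim E^{1/2}=o(1)$, and Theorem 1.3 is proved. ∎

## Appendix A. Auxiliary results

### A.1. Interpolation in time

**Lemma A.1.** *Let $Z=\lambda\partial_t$ and $0<A_1\le A_2$. Suppose that a function $f$ on $[0,t]\times\Omega$, or on $[0,t]\times\Sigma$, satisfies*
$$\sup\|f\|_{H^r}+\sum_{i<n}\|Z^if(0)\|_{H^r}\le A_1,\qquad\sup\|Z^nf\|_{L^2}\le A_2.$$
*Then, for $0\le j<n$ and $0\le r'<(1-j/n)r$,*
$$\sup\|Z^jf\|_{H^{r'}}\le CA_1^{1-j/n}A_2^{j/n},$$
*with $C$ independent of $t$ and $\lambda$.*

*Proof.* Extend $f$ to negative times by its Taylor polynomial of degree $n-1$, multiplied by a cutoff in $t/\lambda$. This preserves the bounds up to a constant. Extend $f$ in space as well, and let $f_l$ be its Littlewood–Paley pieces.

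The Landau–Kolmogorov inequality on a half-line gives
$$\sup\|Z^jf_l\|_{L^2}\le C(2^{-lr}A_1)^{1-j/n}A_2^{j/n}.$$
Multiply by $2^{lr'}$ and sum over $l$. ∎

### A.2. Elliptic estimates

Assume $|\psi|_{L^\infty}\le1$ and $|\psi|_s\le K$. For $r\ge2$ we use the standard tame estimate
$$\|f\|_r\lesssim\|\Delta f\|_{r-2}+|f|_{H^{r-1/2}(\Gamma_t)}+|\partial_3f|_{H^{r-3/2}(\Gamma_b)}+|\psi|_r\|f\|_6.\tag{A.1}$$
The last term can be omitted when $r\le s$. No $L^2$ term is needed, by Poincaré's inequality.

For an integer $r\ge8$ and a field $u$ with $u_3|_{\Gamma_b}=0$, we also have
$$\|u\|_r\le C(|\psi|_8,\|u\|_8)\big(1+\|\operatorname{div}u\|_{r-1}+\|\operatorname{curl}u\|_{r-1}+|T_N\cdot u|_{r-1/2}+|\psi|_r\big).\tag{A.2}$$
To prove this, start from the $H^1$ div-curl estimate [CS; LZ, §7],
$$\|X\|_1\lesssim\|X\|_0+\|\operatorname{div}X\|_0+\|\operatorname{curl}X\|_0+|X\cdot N|_{1/2},$$
valid when $X_3|_{\Gamma_b}=0$. Apply it to the horizontal derivatives of order $r-1$ of $u\circ\Phi$. The commutators are bounded by $C(\|u\|_{r-1}+|\psi|_r)$, and the boundary term by $C(|T_N\cdot u|_{r-1/2}+\|u\|_{r-1})$. Recover the vertical derivatives from the divergence and the curl. Then absorb $\|u\|_{r-1}$ by interpolation.

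### A.3. Paralinearization of the normal derivative

We use the standard paradifferential calculus [Me, ABZ1]. For symbols that are $C^\varrho$ in $x'$, the expansions for products and adjoints hold with a remainder that is $\varrho$ orders lower. Paradifferential operators preserve dyadic frequency ranges up to a constant factor.

The Dirichlet-to-Neumann symbol $\Lambda=\Lambda^{(1)}+\Lambda^{(0)}$ of [AM, ABZ1] satisfies
$$\Lambda^{(1)}=\sqrt{|N|^2|\xi|^2-(\nabla\psi\cdot\xi)^2},\qquad\operatorname{Im}\Lambda^{(0)}=-\tfrac12\partial_{x'}\cdot\partial_\xi\Lambda^{(1)}.$$
Hence $T_\Lambda-T_\Lambda^*$ has order $-1$.

The next lemma is the paralinearization of Alazard and Métivier [AM]. We repeat their argument because we need a source term and a tame bound.

**Lemma A.2.** *If $\partial_3f|_{\Gamma_b}=0$ and $r\ge8$, then*
$$|T_N\cdot\nabla f-T_\Lambda(f-T_{\partial_3f}\psi)|_r\lesssim\|\Delta f\|_{r-1/2}+|f|_{r-1}+|\psi|_r\|f\|_6.$$

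*Proof.* Denote the right side by $\mathcal N$. Use the coordinate $z=x_3-\psi(x')\in[-1,0]$, and put
$$f^\sharp=f-T_{\partial_3f}\psi,\qquad\mathsf D_j=\partial_j-T_{\partial_j\psi}\partial_z\quad(j=1,2).$$
Bony's decomposition gives $(\partial_3f)^\sharp=\partial_zf^\sharp$ and $(\partial_{x_j}f)^\sharp=\mathsf D_jf^\sharp+\mathcal R_j$, where
$$\mathcal R_j=(T_{\partial_j\psi\,\partial_z^2f}-T_{\partial_j\psi}T_{\partial_z^2f})\psi-R(\partial_zf,\partial_j\psi).$$
Both $\mathcal R_j$ and $\partial_z\mathcal R_j$ are $O(|\psi|_r\|f\|_6)$ in $L^\infty_zH^{r+1}$. Applying these identities twice shows that
$$(\mathsf D_1^2+\mathsf D_2^2+\partial_z^2)f^\sharp=O(\mathcal N)\quad\text{in }L^2_zH^{r-1/2}.$$
By (A.1), $\partial_z^if^\sharp=O(\mathcal N)$ in $L^2_zH^{r-1/2-i}$ for $i\le2$.

By [AM; ABZ1, §3], there are first-order symbols $\Lambda_\pm$, with $\pm\operatorname{Re}\Lambda_\pm^{(1)}\ge c|\xi|$ and $\Lambda=|N|^2\Lambda_+-i\nabla\psi\cdot\xi$, such that
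$$\mathsf D_1^2+\mathsf D_2^2+\partial_z^2=T_{|N|^2}(\partial_z-T_{\Lambda_-})(\partial_z-T_{\Lambda_+})+\sum_{i=0}^2\mathcal S_i\partial_z^i,$$
where $\mathcal S_i$ has order $-i$. Therefore $\mathsf w=(\partial_z-T_{\Lambda_+})f^\sharp$ is $O(\mathcal N)$ in $L_z^2H^{r-3/2}$, and it solves a forward parabolic equation with source $O(\mathcal N)$ in $L_z^2H^{r-1/2}$.

For such an equation with zero initial value, a source in $L^2_zH^{r'-1/2}$ gives a solution in $C_zH^{r'}\cap L^2_zH^{r'+1/2}$ [ABZ2, Prop. 2.18]. Apply this twice, with cutoffs in $z$ that vanish near $z=-1$. We get $|\mathsf w(0)|_r\lesssim\mathcal N$.

Finally, at $z=0$ and modulo $O(\mathcal N)$ in $H^r$,
$$T_N\cdot\nabla f=T_{|N|^2}\partial_zf^\sharp-T_{\nabla\psi}\cdot\nabla f^\sharp=T_\Lambda f^\sharp.\qquad∎$$

## Appendix B. Construction of initial data

Let $(\psi_0,w_0)\in H^\infty$ satisfy $|\psi_0|_{L^\infty}\le\frac12$, $\operatorname{div}w_0=0$ and $(w_0)_3|_{\Gamma_b}=0$. We construct data that are compatible up to order $S$, with $u_0-w_0=O(\lambda^2)$, and for which the left side of (H2) is $O(\lambda^2)$. The bounds hold in every Sobolev norm, uniformly in $\sigma$. Related constructions appear in [LL, DL, LZ].

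Start with $u_0=w_0$ and $\check h_0=P$, where $P$ is defined in Section 3.5. The left side of (H2) vanishes. The conditions of order zero hold, and so does the condition of order one on the bottom.

Suppose that the conditions of order less than $j$ hold and that the left side of (H2) is $O(\lambda^2)$. Apply the proof of Lemma 3.1 with $\lambda^2$ in place of $\delta$. It shows that the defects in the conditions of order $j$, namely
$$\big(q^{(j)}-\lambda\beta^{(j)}-\lambda^2gu_3^{(j-1)}\big)\big|_{\Gamma_0}\qquad\text{and}\qquad u_3^{(j)}\big|_{\Gamma_b},$$
are $O(\lambda^2)$.

These expressions contain at most $j$ vertical derivatives of the data. By (3.4), the derivatives of order exactly $j$ enter linearly, with a coefficient bounded away from zero. They enter through $\partial_3^jq$ or through the normal component of $\partial_3^ju$, according to the parity of $j$.

Add to the relevant unknown a term $f(x')z^j$, cut off away from the boundary, where $z$ is the vertical distance to that boundary. A suitable $f=O(\lambda^2)$ removes the defect. This does not affect the conditions of lower order, and it keeps the left side of (H2) of size $O(\lambda^2)$. After finitely many steps we obtain the required data.

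One may then add to $u_0$ any smooth field that is compactly supported in $\Omega_0$ and has size $O(\delta_*|\log\lambda|)$. This preserves the compatibility conditions and (H2), and it gives acoustic waves of the full size allowed by Theorem 1.1.
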